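\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Lagrangian universality for 2D Euler]{Global-in-time Lagrangian universality of the unforced 2D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth path $(F_s)_{s\geq 0}$ of area-preserving diffeomorphisms of $\R^2$ is followed for all time, after a change of the time variable, by the particles of a single smooth solution of the 2D incompressible Euler equations. There is no force or boundary, and the vorticity is a Schwartz function. On any given disc of particle labels, the error and all its derivatives tend to zero as fast as one wishes. In particular, a region of an ideal fluid can approach every shape and position, reproduce the iterates of any area-preserving map of the disc, or mix every passive scalar that it carries.
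\end{abstract}

\maketitle

\section{Introduction}

We study the incompressible Euler equations in $\R^2\times[0,\infty)$, written for the vorticity $\omega$:
\begin{equation}\label{euler}
\p_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{|x|^2}.
\end{equation}
The usual factor $1/2\pi$ has been absorbed into the time variable. Every $\omega_0$ in the Schwartz class $\cS$ gives rise to a unique global smooth solution \cite{Ch,MB}. Its flow map, defined by
\[
\p_t\Phi_t=u(t,\Phi_t),\qquad \Phi_0=\id,
\]
is a path of area-preserving diffeomorphisms, and formally a geodesic in the group of such maps \cite{Ar}. This paper is concerned with the following universality problem: which paths can the particles of a planar ideal fluid trace, over an infinite time, when nothing acts on the fluid from outside?

With an external control, and on a finite time interval, much is known. Glass and Horsin \cite{GH} used a boundary control for the 2D Euler equations to move a Jordan curve approximately onto another one enclosing the same area. Nersesyan \cite{Ne} proved approximate controllability of the flow map of the Navier--Stokes system by a finite-dimensional force. We refer to Agrachev and Kazandjian \cite{AK} for controllability on the group of volume-preserving diffeomorphisms. Similarly, the mixing flows of \cite{ACM,EZ} are prescribed by hand, and those of \cite{BBP} are sustained by a random force.

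For the unforced equations, universality has been studied intensively since the work of Tao \cite{Tao}, mostly by adapting the geometry to the desired dynamics. Cardona, Miranda, Peralta-Salas and Presas embedded arbitrary non-autonomous flows in steady Euler flows on Riemannian manifolds of high dimension \cite{CMPP1}. They also realized every area-preserving diffeomorphism of the disc that is the identity near the boundary as a return map of a steady three-dimensional flow, for a suitable metric \cite{CMPP2}. For the Euclidean metric in $\R^3$ there are Beltrami fields that simulate Turing machines \cite{CMP}, and Beltrami fields whose return maps approximate all conservative maps of the disc \cite{BFP}. These constructions have no planar counterpart, since a steady planar flow preserves its stream function. Time-dependent planar flows are constrained as well, for instance by the stability of twisting \cite{DEJ}.

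The difficulty in two dimensions is that a time-dependent solution has to be controlled for all time. The closest results to ours in this respect concern three vortices that move apart self-similarly. Following Iftimie and Marchioro \cite{IM}, Zbarsky \cite{Zb} proved that three concentrated patches can follow such a motion forever. D\'avila, del Pino, Musso and Parmeshwar \cite{DPMP} constructed more regular solutions of this kind, with cores of bounded size.

Here we solve the problem, up to the parametrization of time, for the Euclidean plane: every path occurs.

\subsection{Main results}

We write $D_R$ for the closed disc of radius $R$ centred at the origin, and we call a map area-preserving if its Jacobian equals $1$. An \emph{incompressible motion} is a family $(F_s)_{s\geq0}$ of area-preserving diffeomorphisms of $\R^2$, smooth in $(s,x)$, with $F_0=\id$. No bounds are assumed as $s\to\infty$ or $|x|\to\infty$.

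Our first result says that one solution reproduces all the successive stages of a given motion, on discs that grow arbitrarily fast and with errors that decay arbitrarily fast.

\begin{thm}[Universality]\label{thm1}
Let $(F_s)$ be an incompressible motion, and for each integer $n\geq 0$ let $R_n,\varepsilon_n>0$ and $m_n\in\mathbb N$. There exist $\omega_0\in\cS$ and an increasing homeomorphism $\theta$ of $[0,\infty)$ such that the flow map of the solution of \eqref{euler} satisfies
\[
\big\|\Phi_{\theta(s)}\circ\Phi_{\theta(n)}^{-1}-F_s\circ F_n^{-1}\big\|_{C^{m_n}(D_{R_n})}\leq\varepsilon_n
\]
for all $n\geq0$ and $s\in[n,n+1]$.
\end{thm}

The errors made at all the stages can then be absorbed into a single relabelling of the particles.

\begin{thm}[Shadowing for all time]\label{thm2}
Let $(F_s)$ be an incompressible motion, let $R>0$, and let $\varepsilon_n>0$ for $n\geq0$. There exist $\omega_0\in\cS$, an increasing homeomorphism $\theta$ of $[0,\infty)$ and a smooth area-preserving embedding $h\colon D_R\to\R^2$ such that
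\[
\big\|\Phi_{\theta(s)}\circ h-F_s\big\|_{C^{n}(D_R)}\leq\varepsilon_n
\]
for all $n\geq0$ and $s\in[n,n+1]$.
\end{thm}

Taking $s=0$ shows that $h$ is close to the identity.

\begin{corollary}\label{cor}
For each of the following properties there are $\omega_0\in\cS$ and a smooth area-preserving embedding $h\colon D_1\to\R^2$ for which it holds.
\begin{enumerate}
\item[(i)] For every area-preserving diffeomorphism $G$ of $\R^2$ there are times $t_n\to\infty$ with $\Phi_{t_n}\circ h\to G$ in $C^\infty(D_1)$. In particular, every particle of $h(D_1)$ has a dense trajectory in $\R^2$.
\item[(ii)] For a given area-preserving diffeomorphism $F$ of $D_1$ and given $\varepsilon_n>0$, there are times $t_n\to\infty$ with $\|\Phi_{t_n}\circ h-F^n\|_{C^n(D_1)}\leq\varepsilon_n$.
\item[(iii)] For every $\rho_0\in L^1$ supported in $h(D_1)$, the passive scalar $\rho_0\circ\Phi_t^{-1}$ converges to $\pi^{-1}\big(\int\rho_0\big)\mathbf 1_{D_1}$ in the sense of measures as $t\to\infty$.
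\end{enumerate}
\end{corollary}

The change of time is necessary, because $u$ is bounded. It is also impossible, in general, to control all the particles in Theorem~\ref{thm2}. Indeed, suppose that $F_s=F_1$ for $s\geq1$ and that $\varepsilon_n\to0$. Given a loop $\sigma(a)$ in $D_R$, set $y=\Phi_t\circ h\circ\sigma$. The circulation $\oint\p_ty\cdot\p_ay\,da$ is constant by Kelvin's theorem. Its integral over $[t,t+1]$ tends to $0$, because $y$ converges in $C^1$ and $\p_ty$ is bounded. Hence $\omega_0$ vanishes on $h(D_R)$.

We also point out what is not proved. We have no useful bound on $\theta$, so Corollary~\ref{cor}(iii) gives no rate of mixing in physical time. Our vorticities have positive integral, so $u(t)$ lies in $L^p$ for all $p>2$ but not in $L^2$. The method does not apply in a bounded domain.

\subsection{Ideas of the proof}

The fluid near the origin is stirred by distant vortices, which then have to leave for good. The basic block is a configuration of ten vortices on two concentric regular pentagons, which expands like $t^{1/2}$. Self-similar motions of two polygons are classical, see \cite{KPRG}. If the configuration starts at radius $r\gg1$, then the velocity that it induces near the origin is integrable in time. In complex notation, it displaces a particle at $z$ by about $r^{-3}w\bar z^4$, and the argument of $w$ can be chosen by rotating the pentagons. For one particular shape we find a rapidly decaying mode that breaks the symmetry, and exciting it adds a translation $r^{-3}v$.

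The fields $v+w\bar z^4$ are irrotational, but their Lie brackets generate all polynomial divergence-free fields. By a standard averaging argument from control theory \cite{Liu}, any motion can therefore be approximated by a sequence of such small displacements.

To perform infinitely many displacements we superpose infinitely many blocks, which we call levels. Each level is much weaker than the previous ones, so it is carried passively until they have moved far away. Infinite sums of pieces with decreasing amplitudes, each evolving on its own time scale, are used for instance in \cite{CMO}. There the pieces are kept apart in space. Here all the levels surround the same point and expand at the same rate, so their interaction does not decay in similarity variables, and in the long run it could destroy the expansion. We avoid this by adjusting the circulations and shapes so that the levels together form one exact self-similar configuration.

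It remains to show that smooth vortices can follow this configuration, which is unstable. We confine each vortex by a variant of Zbarsky's renormalized moments \cite{Zb}, which builds on the moment method of \cite{Ma,ISG}. We remove the unstable and the slowly decaying modes by a topological choice of the initial positions. This is Wa\.zewski's shooting method \cite{Wa}, used for multi-solitons in \cite{CMM}, and we adapt it to levels that start at different times.

\subsection{Outline of the paper}

Section~\ref{sec_prel} contains notation and two approximation lemmas for flows. In Section~\ref{sec_points} we study the point vortex configurations, and in Section~\ref{sec_conf} we prove the confinement estimate for one level. The levels are glued in Section~\ref{sec_glue}, and the main results are deduced in Section~\ref{sec_proofs}.

\section{Notation and preliminaries}\label{sec_prel}

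We identify $\R^2$ with $\CC$, so that $K(z)=i/\bar z$ and $K(\lambda z)=K(z)/\bar\lambda$. A dot between two vectors denotes their real scalar product. The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants, unless a dependence is shown by a subscript. We set
\[
\cO:=\{y\in\CC: 1/2\leq|y|\leq2\},
\]
and we recall the inequality
\begin{equation}\label{bs}
\|K*f\|_{L^\infty}\leq C\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2}.
\end{equation}

For $\omega_0$ in a bounded subset of $\cS$, the functions $u$ and $\Phi_t^{\pm1}-\id$ are bounded together with all their derivatives on compact time intervals, and $\omega(t)\in\cS$; see \cite{Ch,MB}. Moreover,
\begin{equation}\label{cont}
\omega_0\mapsto\big(u,\ \Phi_t^{\pm1}-\id\big)\ \text{ is continuous from $\cS$ to $C([0,T];C^m_b(\R^2))$}
\end{equation}
for all $T$ and $m$. This follows by estimating the difference of two vorticities in $L^1\cap L^\infty$ with \eqref{bs} and Gronwall's inequality, and then interpolating.

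\begin{lemma}[Stability of flows]\label{lem_flow}
Let $m\geq1$, and let $U$ be a smooth vector field on $[0,1]\times\CC$ whose flow $\varphi_s$ maps $D_R$ into $D_{R'-1}$ for $s\in[0,1]$. Given $M,\varepsilon>0$, there is $\delta>0$ with the following property. If $\tilde U$ is piecewise smooth in $s$, smooth in space, and
\[
\int_0^1\|\tilde U\|_{C^{m+1}(D_{R'})}\,ds\leq M,\qquad
\sup_{s\in[0,1]}\Big\|\int_0^s(\tilde U-U)\,ds'\Big\|_{C^0(D_{R'})}\leq\delta,
\]
then its flow is defined on $D_R$ and $\|\tilde\varphi_s-\varphi_s\|_{C^m(D_R)}\leq\varepsilon$ for $s\in[0,1]$.
\end{lemma}

\begin{proof}
The field $P(s)=\int_0^s(\tilde U-U)\,ds'$ is bounded in $C^2(D_{R'})$, so by interpolation it tends to $0$ in $C^1(D_{R'})$ as $\delta\to0$. Hence
\[
\int_0^s(\tilde U-U)(s',\varphi_{s'})\,ds'=P(s,\varphi_s)-\int_0^s(U\cdot\nabla P)(s',\varphi_{s'})\,ds'
\]
tends to $0$ uniformly. By Gronwall's inequality, $\tilde\varphi_s(D_R)$ stays in $D_{R'}$ and $\tilde\varphi_s-\varphi_s\to0$ uniformly. Both flows are bounded in $C^{m+1}(D_R)$, and we conclude by interpolation.
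\end{proof}

\begin{lemma}[Two controls suffice]\label{lem_control}
Let $U$ be a smooth divergence-free field on $[0,1]\times\CC$ whose flow $\varphi_s$ is defined on $D_R$ for $s\in[0,1]$. Given $m\geq1$ and $\varepsilon>0$, there are smooth $v,w\colon[0,1]\to\CC$ such that the flow of $v(s)+w(s)\bar z^4$ is defined on $D_R$ and is $\varepsilon$-close to $\varphi_s$ in $C^m(D_R)$ for all $s\in[0,1]$.
\end{lemma}

\begin{proof}
Define finite-dimensional real vector spaces of divergence-free fields by
\[
\mathcal X_0=\{v+w\bar z^4: v,w\in\CC\},\qquad \mathcal X_{j+1}=\mathcal X_j+\operatorname{span}[\mathcal X_j,\mathcal X_j].
\]
We claim that their union contains all polynomial divergence-free fields. The corresponding stream functions span a complex vector space that contains $z,\bar z,z^5,\bar z^5$ and is closed under the bracket $f_zg_{\bar z}-f_{\bar z}g_z$. Brackets with $\bar z$ and $z$ are derivatives, so this space contains $z^2,z^3,\bar z^2$. The bracket with $\bar z^2$ is a multiple of $\bar z\p_z$, so with $z^n$ the space contains all monomials of degree $n$. In particular it contains $z^2\bar z$, whose bracket with $z^n$ is a nonzero multiple of $z^{n+1}$. The claim follows by induction.

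Approximating the stream function of $U$ by polynomials and using Lemma~\ref{lem_flow}, we may assume that $U$ is a smooth curve in $\mathcal X_{j+1}$ for some $j$. It is then a smooth curve in $\mathcal X_j$ plus finitely many brackets of such curves. We remove these brackets one at a time. Write $U=A_0+[A_1,A_2]$, where $[A_1,A_2]=DA_2\,A_1-DA_1\,A_2$, and replace $U$ by
\[
U_n=A_0+\sqrt{2n}\,(A_1\cos ns+A_2\sin ns).
\]
The change of variables $y=z-\sqrt{2/n}\,(A_1\sin ns-A_2\cos ns)$ tends to the identity in $C^\infty$ on compact sets. It turns $U_n$ into
\[
A_0-2(DA_1\sin ns-DA_2\cos ns)(A_1\cos ns+A_2\sin ns)+o(1),
\]
where the error tends to $0$ locally uniformly with all its spatial derivatives. The average of this field over the fast variable $ns$ is $U+o(1)$. Thus Lemma~\ref{lem_flow}, applied on a disc slightly larger than $D_R$, shows that the flow of $U_n$ tends to $\varphi_s$ in $C^m(D_R)$, uniformly in $s$. After finitely many such steps we obtain a curve in $\mathcal X_j$, and eventually one in $\mathcal X_0$.
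\end{proof}

\section{Expanding configurations of point vortices}\label{sec_points}

For circulations $g=(g_\alpha)$ and distinct points $\zeta=(\zeta_\alpha)$ we write
\[
V_\alpha(g,\zeta)=\sum_{\beta\neq\alpha}g_\beta K(\zeta_\alpha-\zeta_\beta).
\]
If $V(g,\zeta)=\mu\zeta$ and $\re\mu=1/2$, then $t^\mu\zeta$ solves the point vortex system.

\subsection{The double pentagon}

Let $\varpi=e^{2\pi i/5}$. The \emph{double pentagon} with parameters $(a,b,z)\in\R^2\times\CC$ is the configuration $(g,\zeta)\in\R^{10}\times\CC^{10}$ with circulation $a$ at the five points $z\varpi^l$ and circulation $b$ at the five points $\varpi^l$. We fix
\[
\mu=\tfrac12+i\Omega,\qquad\Omega=\tfrac{23}8,
\]
and we denote by $(g^\circ,\zeta^\circ)$ a double pentagon with
\begin{equation}\label{base}
a=\tfrac58,\qquad b=-\tfrac a2,\qquad z^5=\tfrac{1+i}8.
\end{equation}
Note that $|z|^2=1/2$, and that
\begin{equation}\label{harmonic}
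\sum_{\alpha\neq\beta}g^\circ_\alpha g^\circ_\beta=20a^2+20b^2+50ab=0.
\end{equation}
By symmetry, for a double pentagon the vector $V(g,\zeta)-\mu\zeta$ is determined by its components at the vertices $z$ and $1$. We denote these by $\mathcal G(a,b,z)\in\CC^2$.

\begin{lemma}\label{lem_base}
At the point \eqref{base}, $\mathcal G$ vanishes and its real derivative is invertible.
\end{lemma}

\begin{proof}
Put $Z=z^5$, $Y=(1-Z)^{-1}$, $\rho=|z|^2$ and $\kappa=i\bar\mu=(23+4i)/8$. We have
\begin{equation}\label{sums}
\sum_{l=1}^4\frac1{1-\varpi^l}=2,\qquad\sum_{l=0}^4\frac1{y-z\varpi^l}=\frac{5y^4}{y^5-z^5},
\end{equation}
and therefore
\[
iz\,\overline{\mathcal G_1}=2a+5b(1-Y)-\kappa\rho,\qquad i\,\overline{\mathcal G_2}=2b+5aY-\kappa.
\]
At \eqref{base} we have $5Y=(28+4i)/5$, and both expressions vanish.

Let dots denote a variation in the kernel of the derivative. The second equation gives $5a\dot Y=-2\dot b-5Y\dot a$, and then the first one gives
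\[
\kappa\dot\rho=(4-5Y)\big(\tfrac12\dot a+\dot b\big).
\]
Since $4-5Y=-(8+4i)/5$ is not a real multiple of $\kappa$, we get $\dot\rho=0$ and $\dot b=-\dot a/2$. Hence $25a\dot Y=-(23+4i)\dot a$. Now $\dot\rho=0$ means that
\[
\frac{\dot Z}Z=\frac{(1-Z)^2}Z\,\dot Y=\frac{17-31i}8\,\dot Y
\]
is purely imaginary. As $\re\big((17-31i)(23+4i)\big)=515$, we conclude that $\dot a=0$, and so the variation is zero.
\end{proof}

From now on all double pentagons lie in a small fixed neighbourhood of $(g^\circ,\zeta^\circ)$. By \eqref{sums}, such a configuration induces the velocity
\[
W(y)=\sum_\alpha g_\alpha K(y-\zeta_\alpha)=5i\bar y^4\Big(\frac a{\bar y^5-\bar z^5}+\frac b{\bar y^5-1}\Big).
\]
In particular,
\begin{equation}\label{Wexp}
W(y)=w\bar y^4+O(|y|^9)\quad\text{for }|y|\leq\tfrac12,\qquad w=-5i\,(a\bar z^{-5}+b).
\end{equation}
The value $w^\circ$ of $w$ at \eqref{base} is not zero. We also set $\Psi(q,y)=q^{-1}W(qy)$. For $y\in\cO$, the function $\Psi$, its derivatives of order at most two in $(y,a,b,z)$, and $|q|\,|\nabla_q\Psi|$ are all
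\begin{equation}\label{Psi}
O(|q|^3)\quad\text{if }|q|\leq\tfrac14,\qquad\qquad O(|q|^{-2})\quad\text{if }|q|\geq4.
\end{equation}

\subsection{Nested configurations}

Consider double pentagons $(g_k,\zeta_k)$, $1\leq k\leq N$, with associated functions $W_k$ and $\Psi_k$, and numbers $\lambda_k\in\CC\setminus\{0\}$. The points $\lambda_k\zeta_{k\alpha}$ with circulations $|\lambda_k|^2g_{k\alpha}$ form a self-similar configuration with exponent $\mu$ exactly when, for all $k$ and $\alpha$,
\begin{equation}\label{nested}
V_\alpha(g_k,\zeta_k)-\mu\zeta_{k\alpha}+\Theta_k(\zeta_{k\alpha})=0,\qquad
\Theta_k(y):=\sum_{j\neq k}\Psi_j(\lambda_k/\lambda_j,y).
\end{equation}

\begin{lemma}\label{lem_nested}
There is $q_*>0$, independent of $N$, with the following property. Let $q_k=|\lambda_{k+1}/\lambda_k|\leq q_*$ for $1\leq k<N$, and let $q_0=q_N=0$. Then \eqref{nested} has a solution $(g_k^N,\zeta_k^N)_{k\leq N}$ such that
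\[
|(g_k^N,\zeta^N_k)-(g^\circ,\zeta^\circ)|+\|\Theta_k\|_{C^2(\cO)}\leq C(q_{k-1}+q_k).
\]
Moreover, $|(g^N_k,\zeta^N_k)-(g^{N-1}_k,\zeta^{N-1}_k)|\leq Cq_{N-1}$ for $k<N$.
\end{lemma}

\begin{proof}
By symmetry it suffices to impose \eqref{nested} at two vertices for each $k$. The system then reads $\mathcal G(a_k,b_k,z_k)=-(\Theta_k(z_k),\Theta_k(1))$. We give the space of parameters the maximum norm over $k$. Summing \eqref{Psi} over $j$, we see that $\|\Theta_k\|_{C^2(\cO)}$, the right-hand side and its Lipschitz constant are $O(q_{k-1}+q_k)$. By Lemma~\ref{lem_base}, the contraction principle applies in a ball of fixed radius, and it gives the first bound. Deleting the level $N$ changes the other equations by $O(q_{N-1})$, which gives the second bound.
\end{proof}

\subsection{A decaying mode that moves the centre}

In similarity variables, the linearization of the point vortex system at $\zeta^\circ$ is $\cL=\cB-\mu$, where
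\[
(\cB\delta)_\alpha=-i\sum_{\beta\neq\alpha}g^\circ_\beta\,\frac{\bar\delta_\alpha-\bar\delta_\beta}{(\bar\zeta^\circ_\alpha-\bar\zeta^\circ_\beta)^2},\qquad\delta\in\CC^{10}.
\]
To first order, a displacement $\delta$ of the vortices changes the velocity at the origin by
\[
\cM\delta=i\sum_\alpha g^\circ_\alpha\,\bar\delta_\alpha\,(\bar\zeta_\alpha^\circ)^{-2}.
\]
Both $\cB$ and $\cM$ are antilinear.

\begin{lemma}\label{lem_mode}
Let $\nu=\sqrt{206}/8$. There is a real-linear map $\psi\colon\CC\to\CC^{10}$ such that
\[
\cL\psi(v)=-\big(\tfrac12+\nu\big)\psi(v),\qquad\cM\psi(v)=(\nu-i\Omega)v.
\]
\end{lemma}

\begin{proof}
Let $\mathcal V_n$ be the space of vectors that, on each pentagon, are a multiple of $((\zeta^\circ_\alpha)^n)_\alpha$. By rotational symmetry $\cB$ maps $\mathcal V_n$ into $\mathcal V_{2-n}$, so the complex-linear map $\cB^2$ preserves the two-dimensional space $\mathcal V_0$. The Hermitian form $(\delta,\delta')_g=\sum g^\circ_\alpha\delta_\alpha\bar\delta'_\alpha$ satisfies $(\cB\delta,\delta')_g=(\cB\delta',\delta)_g$, and $\cB\mathbf1=0$ for $\mathbf 1=(1,\dots,1)$.

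Let $d\in\mathcal V_0$ be equal to $1$ on the inner pentagon and to $2$ on the outer one. It spans the orthogonal complement of $\mathbf1$ in $\mathcal V_0$. Since $(\cB^2d,\mathbf1)_g=0$, we obtain
\[
\cB^2d=\frac{(\cB d,\cB d)_g}{(d,d)_g}\,d.
\]
Differentiating \eqref{sums}, we find that $\overline{(\cB d)_\alpha}\,(\zeta^\circ_\alpha)^2$ equals $\frac12ia\Sigma_1$ on the inner pentagon and $ia\Sigma_2$ on the outer one, where, with $Z=(1+i)/8$,
\[
\Sigma_1=\frac{5Z(Z+4)}{(1-Z)^2}=\frac{53+104i}{25},\qquad
\Sigma_2=\frac{5(1+4Z)}{(1-Z)^2}=\frac{208+144i}{25}.
\]
Thus $(\cB d,\cB d)_g=5a^3\big(|\Sigma_1|^2-\frac12|\Sigma_2|^2\big)=-147a^3$, while $(d,d)_g=-5a$. Hence $\cB^2d=\frac{735}{64}d$.

Let $A=\cB-i\Omega=\cL+\frac12$. Since $\cB$ is antilinear, $A^2=\cB^2-\Omega^2$. Therefore $A^2(\varsigma d)=\nu^2\varsigma d$ for every $\varsigma\in\CC$, and
\[
\psi_\varsigma:=(A-\nu)(\varsigma d)=\bar\varsigma\,\cB d-(\nu+i\Omega)\varsigma d
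\]
satisfies $A\psi_\varsigma=-\nu\psi_\varsigma$. Finally, $\cM$ vanishes on $\mathcal V_0$, so
\[
\cM\psi_\varsigma=\varsigma\,\cM\cB d=-\tfrac52a^2(4\Sigma_1-\Sigma_2)\,\varsigma.
\]
As $4\Sigma_1\neq\Sigma_2$, we can take $\varsigma$ to be a suitable multiple of $v$.
\end{proof}

We now fix $c\in(2/3,3/4)$ such that no eigenvalue of $\cL$, regarded as an operator on $\R^{20}$, has real part $-c$. Then $\R^{20}=E^+\oplus E^-$, where $E^\pm$ are invariant under $\cL$, and there are a scalar product making them orthogonal and a number $b_0\in(0,1/8)$ such that
\begin{equation}\label{split}
\pm\langle(\cL+c)\xi,\xi\rangle\geq b_0|\xi|^2\qquad\text{for }\xi\in E^\pm.
\end{equation}
We use this scalar product on $\CC^{10}$ from now on, and we write $\xi=\xi^++\xi^-$.

\section{Confinement of the vorticity}\label{sec_conf}

In this section we consider one level in a weak external field, with time variable $\tau\in[1,\tau_*]$. Let $f_\alpha(\tau)$ be ten smooth, compactly supported probability densities transported by
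\[
K*\sum_\alpha g_\alpha f_\alpha+U,
\]
where $U$ is smooth and divergence-free. We set
\[
x_\alpha=\int xf_\alpha\,dx,\qquad I_\alpha=\int|x-x_\alpha|^2f_\alpha\,dx,\qquad R_\alpha=\max_{x\in\supp f_\alpha}|x-x_\alpha|.
\]

\begin{prop}\label{prop_conf}
There are $\eta,\epsilon_0\in(0,1/100)$ with the following property. Let $\epsilon\leq\epsilon_0$ and $|g-g^\circ|\leq\eta$, and suppose that $f_\alpha\leq\epsilon^{-2}$ and $\diam\supp f_\alpha\leq3\epsilon$ at $\tau=1$. Suppose also that, on $[1,\tau_*]$,
\[
|\tau^{-\mu}x_\alpha-\zeta^\circ_\alpha|\leq\eta,\qquad|\nabla U|\leq\ell(\tau)\ \text{ on }\tau^{1/2}\cO,
\]
where $\int_{\tau_1}^{\tau_2}\ell\leq1+\eta\log(\tau_2/\tau_1)$ for all $\tau_1\leq\tau_2$. Then, on $[1,\tau_*]$,
\[
I_\alpha\leq C\epsilon\,\tau^{1/4},\qquad R_\alpha\leq C\epsilon^{1/12}\tau^{1/2}.
\]
\end{prop}

We first compare the velocity of a vortex with that of a point vortex. For a probability density $f$ we write $M_n=\int|y|^nf\,dy$.

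\begin{lemma}\label{lem_sym}
Let $f$ be a bounded probability density supported in $D_R$, and let $m\geq2$. If $G\in C^2(D_R)$, $\nabla G(0)=0$ and $|\nabla^2G(y)|\leq|y|^m$, then
\[
\Big|\int\nabla G\cdot(K*f-K)\,f\,dy\Big|\leq C_mM_1M_{m-1}.
\]
\end{lemma}

\begin{proof}
Let $B(y,y')=\frac12(\nabla G(y)-\nabla G(y'))\cdot K(y-y')$. The integral equals
\[
\iint\big(B(y,y')-B(y,0)-B(0,y')\big)f(y)f(y')\,dy\,dy'.
\]
By symmetry it suffices to bound the bracket by $C_m|y|^{m-1}|y'|$ when $|y'|\leq|y|$. If $|y'|\geq|y|/2$, each of the three terms is at most $|y|^m$. If $|y'|<|y|/2$, we use $|K(y-y')-K(y)|\leq2|y'||y|^{-2}$ and $|\nabla G(y')|\leq|y'|^{m+1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_conf}]
The constants below do not depend on $\eta$ or $\epsilon$. We choose $\eta$ small, and then $\epsilon_0$ small in terms of $\eta$. By a continuity argument we may assume that $R_\alpha\leq\eta\tau^{1/2}$ for all $\alpha$. The ten supports then lie in $\tau^{1/2}\cO$, at mutual distances comparable to $\tau^{1/2}$. Put $\ell_1=\ell+\eta/\tau$. For each of the finitely many constants $C'$ that occur below we have, if $\eta$ is small,
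\begin{equation}\label{gron}
\exp\Big(C'\int_{\tau_1}^{\tau_2}\ell_1\Big)\leq C(\tau_2/\tau_1)^{1/8}.
\end{equation}

\emph{Energy.} Let $\omega=\sum g_\alpha f_\alpha$ and $H=\iint\log|x-x'|\,\omega(x)\omega(x')\,dx\,dx'$. The self-induced velocity conserves $H$, and $|U(x)-U(x')|\leq C\ell|x-x'|$ on $\tau^{1/2}\cO$. Hence $|\dot H|\leq C\ell$. By \eqref{harmonic}, the terms of $H$ with $\alpha\neq\beta$ add up to $O(1+\eta\log\tau)$. Comparing with $\tau=1$, we get
\[
\sum_\alpha g_\alpha^2\iint\log\frac{|x-x'|}\epsilon\,f_\alpha(x)f_\alpha(x')\,dx\,dx'\leq C+C\eta\log\tau.
\]
Since $f_\alpha\leq\epsilon^{-2}$, the negative part of the logarithm contributes $O(1)$. Thus the set $\{|x-x'|>\epsilon^{1/2}\tau^{1/8}\}$ has $f_\alpha\otimes f_\alpha$-measure at most
\[
\frac{C+C\eta\log\tau}{\frac12\log(1/\epsilon)+\frac18\log\tau}\le C\eta.
\]
Fix $\alpha$ and put $f(y)=f_\alpha(x_\alpha+y)$, so that $M_2=I_\alpha$. As $\int yf=0$, we have $M_1\leq\iint|y-y'|f(y)f(y')$, and the Cauchy--Schwarz inequality gives
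\begin{equation}\label{M1}
M_1^2\leq2\epsilon\tau^{1/4}+C\eta M_2.
\end{equation}

\emph{An approximate first integral.} On the disc $|x-x_\alpha|\leq\eta\tau^{1/2}$, the derivative of $U+\sum_{\beta\neq\alpha}g_\beta K*f_\beta$ differs by $O(\ell_1)$ from the map $y\mapsto\sigma\bar y$, where
\[
\sigma(\tau)=-i\,\tau^{-2\bar\mu}\sum_{\beta\neq\alpha}g^\circ_\beta(\bar\zeta^\circ_\alpha-\bar\zeta^\circ_\beta)^{-2},\qquad|\sigma|+\tau|\dot\sigma|\leq C/\tau.
\]
The centre $x_\alpha$ moves with the $f_\alpha$-average of this field. Hence a particle of $\supp f$ satisfies
\begin{equation}\label{particle}
\dot y=g_\alpha K*f(y)+\sigma\bar y+O\big(\ell_1(|y|+M_1)\big).
\end{equation}
Define
\[
Q=g_\alpha^{-1}|y|^2\re(i\bar\sigma y^2),\qquad P=|y|^2+Q.
\]
For $|y|\leq\eta\tau^{1/2}$ we have $\frac12|y|^2\leq P\leq2|y|^2$, $|\nabla^2P|\leq C$ and $|\nabla^2Q|\leq C|y|^2/\tau$. A direct computation gives
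\[
g_\alpha K\cdot\nabla Q=-2\re(\bar\sigma y^2)=-\sigma\bar y\cdot\nabla|y|^2.
\]
Since also $K\cdot\nabla|y|^2=0$, it follows that
\begin{equation}\label{integral}
\big|\p_\tau P+(g_\alpha K+\sigma\bar y)\cdot\nabla P\big|=|\p_\tau Q+\sigma\bar y\cdot\nabla Q|\leq C\frac{|y|^4}{\tau^2}\leq C\ell_1P.
\end{equation}

\emph{Moments.} Let $J_n=\int P^nf$. We have $\int y\cdot(K*f-K)f=0$. Therefore \eqref{particle}, \eqref{integral}, Lemma~\ref{lem_sym} applied to $Q$, and \eqref{M1} give
\[
\dot J_1\leq C\ell_1J_1+CM_1^2/\tau\leq C\ell_1J_1+C\epsilon\tau^{-3/4}.
\]
By \eqref{gron}, $J_1\leq C\epsilon\tau^{1/4}$. This is the first assertion, and it implies $M_1\leq C\epsilon^{1/2}\tau^{1/8}$.

In the same way, Lemma~\ref{lem_sym} applied to $P^{24}$ gives
\[
\dot J_{24}\leq C\ell_1J_{24}+CM_1M_{45}\leq C\ell_1J_{24}+C\epsilon^{1/2}\tau^{1/8}J_{24}^{15/16}.
\]
By \eqref{gron}, $J_{24}^{1/16}\leq C\epsilon^{1/2}\tau^{9/8}$, so that $M_{48}\leq C\epsilon^8\tau^{18}$.

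\emph{Support.} Let $\rho=\epsilon^{1/12}\tau^{1/2}$. The mass of $f$ outside $D_\rho$ is at most $M_{48}\rho^{-48}\leq C\epsilon^4\tau^{-6}$. By \eqref{bs}, this part of $f$ induces a velocity of size at most $C\epsilon\tau^{-3}$. Hence, for $2\rho\leq|y|\leq\eta\tau^{1/2}$,
\[
|y|\,|K*f(y)-K(y)|\leq CM_1/\rho+C\epsilon\leq C\epsilon^{5/12}.
\]
By \eqref{particle} and \eqref{integral}, a particle in this region satisfies $\frac d{d\tau}P\leq C\ell_1P+C\epsilon^{5/12}$. All particles start with $|y|<2\rho$. Integrating from the last time at which $|y|=2\rho$, and using \eqref{gron}, we obtain $P\leq C\epsilon^{1/6}\tau$. This is the second assertion, and it closes the continuity argument.
\end{proof}

\section{Gluing: infinitely many levels}\label{sec_glue}

Here we construct a solution that performs any given sequence of small displacements. We set
\[
w_*=\frac{w^\circ}{4\bar\mu-\mu}\neq0.
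\]

\begin{prop}\label{prop_glue}
There is $r_0\geq10$ with the following property. For $k\geq1$ let $r_k\geq r_0$, and let $v_k,e_k\in\CC$ satisfy $|v_k|\leq1=|e_k|$. Then there exist $\omega_0\in\cS$ and times $0=t_1<t_2<\dots\to\infty$ such that, for all $k$ and all $1\leq m,R\leq r_k/10$,
\begin{gather}
\int_{t_k}^{t_{k+1}}\|u(t)\|_{C^m(D_R)}\,dt\leq C_{m,R}\,r_k^{-3},\label{step1}\\
\sup_{z\in D_R}\Big|\int_{t_k}^{t_{k+1}}u(t,z)\,dt-r_k^{-3}\big(v_k+w_*e_k^5\,\bar z^4\big)\Big|\leq C_R\,r_k^{-4}.\label{step2}
\end{gather}
\end{prop}

We will construct the solution with $t_1\geq1$ and translate time at the end. For each $k$ we choose three numbers, in this order:
\begin{itemize}
\item a large starting time $t_k$, with $t_k\geq k$ and $t_k>t_{k-1}$;
\item a small tolerance $\vartheta_k>0$;
\item a large time scale $T_k$, with $T_k\geq t_k+T_{k-1}$.
\end{itemize}
Here $t_0=T_0=0$. Each of these numbers is subject to finitely many conditions, which we state as they arise. They involve only the given sequences and the numbers chosen earlier. We write $C_k$ for constants that depend only on $r_1,\dots,r_k$ and on $t_j,T_j$ with $j<k$.

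\subsection{Step 1 - initial conditions}

Let
\[
\gamma_k=\frac{r_k^2}{T_k},\qquad\lambda_k=r_ke_kT_k^{-\mu},\qquad\epsilon_k=r_k^{-6},\qquad\psi_k=\psi(r_k^{-4}\bar e_kv_k),
\]
so that $|\lambda_k|^2=\gamma_k$. We say that the level $k$ is \emph{active} at time $t$ if $t\geq t_k$. For such $t$ we put
\[
S_k=T_k+t-t_k,\qquad\tau_k=S_k/T_k,\qquad\Lambda_k=r_ke_k\tau_k^\mu=\lambda_kS_k^\mu.
\]
Note that $t\leq S_k\leq t+T_k$, and that $0\leq S_k-S_j\leq T_k$ for $j<k$.

We take the $T_k$ so large that Lemma~\ref{lem_nested} applies for every $N$ and gives
\begin{equation}\label{dev}
|(g_k^N,\zeta^N_k)-(g^\circ,\zeta^\circ)|+\|\Theta_k\|_{C^2(\cO)}\leq r_k^{-6}\qquad\text{for }k\leq N.
\end{equation}

Let $\mathcal P$ be the closed ball of radius $4$ in $E^+$. We define by induction solutions $\omega^N$ of \eqref{euler}, with flow maps $\Phi^N_t$, that depend continuously on a parameter $p=(p_1,\dots,p_N)\in\mathcal P^N$. We start with $\omega^0=0$. Fix a radial $\phi\in C_c^\infty(\CC)$ supported in $D_1$, with $0\leq\phi\leq1$ and $\int\phi=1$. We would like the vortex $\alpha$ of the level $k$ to have, at time $t_k$, the profile
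\[
\phi_{k\alpha}(x)=\frac1{(r_k\epsilon_k)^2}\,\phi\Big(\frac{x-y_{k\alpha}}{r_k\epsilon_k}\Big),\qquad
y_k=r_ke_k\big(\zeta^\circ+\psi_k+r_k^{-5}p_k\big).
\]
We therefore pull this profile back by the flow of the previous levels, and set
\[
f^0_{k\alpha}=\phi_{k\alpha}\circ\Phi^{k-1}_{t_k},\qquad
\omega^N_0=\sum_{k\leq N}\gamma_k\sum_\alpha g^N_{k\alpha}f^0_{k\alpha}.
\]
The densities $f^0_{k\alpha}\in C_c^\infty$ do not depend on $T_k$ or on $N$. By \eqref{cont} they depend continuously on $p$, as elements of $\cS$. Lemma~\ref{lem_nested} shows that
\begin{equation}\label{conv}
\omega_0^N\to\omega_0^{N-1}\ \text{ in $\cS$ as }T_N\to\infty,\ \text{ uniformly on }\mathcal P^N.
\end{equation}

When $N$ is fixed we omit it from the notation. We write
\[
f_{k\alpha}(t)=f^0_{k\alpha}\circ(\Phi^N_t)^{-1},\qquad u_k=\gamma_k\sum_\alpha g_{k\alpha}K*f_{k\alpha},
\]
so that $u=\sum_{k\leq N}u_k$. Let $x_{k\alpha}(t)$ be the centre of mass of $f_{k\alpha}(t)$. For an active level we define $\delta_k,\xi_k\in\CC^{10}$ by
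\begin{equation}\label{xi}
x_k=\Lambda_k(\zeta_k+\delta_k),\qquad\delta_k=\tau_k^{-1/2-\nu}\psi_k+r_k^{-5}\tau_k^{-c}\,\xi_k.
\end{equation}

We require the following, for all $k\leq N$ and $p\in\mathcal P^N$.
\begin{enumerate}
\item[(A)] The first $N$ Schwartz seminorms of $\omega^N_0-\omega_0^{N-1}$ are less than $2^{-N}$.
\item[(B)] $\|u_k(t)\|_{C^m(\R^2)}<\vartheta_k$ for $t\leq t_k$ and $m\leq\max_{j\leq k}r_j$.
\item[(C)] $\diam\supp f_{k\alpha}(t_k)<3r_k\epsilon_k$ and $|\xi_k(t_k)-p_k|<1$.
\end{enumerate}
These hold by induction on $N$, provided that $T_N$ is large. Indeed, (A) follows from \eqref{conv}. By \eqref{cont} and Lemma~\ref{lem_nested}, $\Phi^N\to\Phi^{N-1}$ on $[0,t_N]$, $\gamma_N\to0$ and $\zeta^N_N\to\zeta^\circ$ as $T_N\to\infty$. This gives (B) and (C) for $k=N$. For $k<N$ they are strict inequalities that hold for $\omega^{N-1}$ on a compact set of parameters, so they persist.

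\subsection{Step 2 - interaction between the levels}

Fix $N$ and $p$. In the variables $x/(r_ke_k)$ and $\tau_k$, the level $k$ is a system of the form studied in Section~\ref{sec_conf}, with circulations $g_k$. We denote by $I_{k\alpha}$ and $R_{k\alpha}$ its second moments and radii in these variables. Consider the bootstrap assumption that every active level satisfies
\begin{equation}\label{boot}
|\xi_k|\leq3,\qquad I_{k\alpha}\leq\tau_k^{1/4},\qquad R_{k\alpha}\leq\eta\,\tau_k^{1/2}.
\end{equation}
It implies that $|\delta_k|\leq Cr_k^{-4}\tau_k^{-c}$. In particular, if $r_0$ is large, the level $k$ is supported in $\{0.6<|x/\Lambda_k|<1.1\}$.

We expand $K$ to second order around the centres of mass, so that the linear terms integrate to zero. Since $c<3/4$, we obtain for every active level $j$
\begin{equation}\label{field}
u_j(\Lambda_jy)=\frac{\Lambda_j}{S_j}\big(W_j(y)+\mathcal E_j(y)\big)\qquad\text{for }|y|\leq\tfrac12\text{ or }|y|\geq2,
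\end{equation}
where
\begin{equation}\label{Ebound}
|\mathcal E_j(y)|+(1+|y|)\,|\nabla\mathcal E_j(y)|\leq C\tau_j^{-c}(1+|y|)^{-2}.
\end{equation}

The next lemma says that the other levels act on the level $k$ as they do in the exact configuration \eqref{nested}, up to a decaying error. We set
\[
U_k(y)=\Lambda_k^{-1}\sum_{j\neq k}u_j(\Lambda_ky),\qquad\varkappa_k=S_k^{-1}+t^{-9/8}.
\]

\begin{lemma}\label{lem_inter}
The numbers $t_k,\vartheta_k,T_k$ can be chosen so that, for all $N$ and $p$, the following holds. If \eqref{boot} holds at time $t$ and the level $k$ is active, then
\[
|\nabla U_k|+\tau_k^{c}\,\big|U_k-S_k^{-1}\Theta_k\big|\leq r_k^{-6}\varkappa_k\qquad\text{on }\cO.
\]
\end{lemma}

\begin{proof}
We estimate separately the contribution of each $j\neq k$ to the left-hand side. If the level $j$ is active, put
\[
\varrho=S_k/S_j,\qquad q=\Lambda_k/\Lambda_j=(\lambda_k/\lambda_j)\varrho^\mu,\qquad
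\Gamma(\varrho)=\varrho\,\Psi_j\big((\lambda_k/\lambda_j)\varrho^\mu,y\big).
\]
We check below that $|q|\leq1/4$ or $|q|\geq4$. By \eqref{field}, the contribution of $j$ to $U_k-S_k^{-1}\Theta_k$ is then
\begin{equation}\label{contrib}
S_k^{-1}\big(\Gamma(\varrho)-\Gamma(1)\big)+S_j^{-1}q^{-1}\mathcal E_j(qy).
\end{equation}

\emph{The levels $j<k$.} Let $\beta=\tau_k/t$, and note that $\beta\leq1/t+1/T_k\leq2/t_k$. Since $|q|^2=r_k^2\tau_k/(\gamma_jS_j)$ and $t\leq S_j\leq C_kt$, we have
\[
C_k^{-1}\beta\leq|q|^2\leq C_k\beta,\qquad\tau_j^{-c}\leq C_k\beta^c\tau_k^{-c}.
\]
In particular $|q|\leq1/4$ if $t_k$ is large. By \eqref{Psi}, $|\Gamma'|\leq C|q|^3$ on $[1,\varrho]$, and $\varrho-1\leq T_k/S_j$. Hence \eqref{contrib} is bounded by
\[
\frac C{S_j}\Big(\frac{|q|^3}{\tau_k}+\frac{\tau_j^{-c}}{|q|}\Big)\leq\frac{C_k}t\big(\beta^{3/2}+\beta^{c-1/2}\big)\tau_k^{-c}.
\]
The contribution to $\nabla U_k$ is at most $CS_j^{-1}(|q|^3+\tau_j^{-c})$. As $c>2/3$, all the levels $j<k$ together contribute at most $C_kt^{-1}\beta^{1/6}$.

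If $t\leq T_k$ then $\beta\leq2/t$, and if $t\geq T_k$ then $t^{-1}\leq2S_k^{-1}$. In both cases
\[
t^{-1}\beta^{1/6}\leq Ct_k^{-1/24}\varkappa_k.
\]
Thus the total contribution is at most $\frac12r_k^{-6}\varkappa_k$ if $t_k$ is large.

\emph{The active levels $j>k$.} The previous case, with $j$ and $k$ exchanged, gives $|q|\geq4$. Now $\varrho\leq1$ and $\varrho|q|^{-2}=\gamma_j/\gamma_k$. By \eqref{Psi}, both $\Gamma$ and its derivative with respect to $\log\varrho$ are $O(\gamma_j/\gamma_k)$ on $[\varrho,1]$. Therefore
\[
|\Gamma(\varrho)-\Gamma(1)|\leq C\frac{\gamma_j}{\gamma_k}(1-\varrho)\leq C\frac{\gamma_j}{\gamma_k}\,\tau_j^{-1}.
\]
Together with \eqref{Ebound}, this bounds \eqref{contrib} by $CS_k^{-1}(\gamma_j/\gamma_k)\tau_j^{-c}$. The contribution to $\nabla U_k$ is at most $CS_k^{-1}\gamma_j/\gamma_k$. Since $\tau_k/\tau_j\leq T_j/T_k$, the level $j$ contributes at most
\[
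CS_k^{-1}\frac{\gamma_j}{\gamma_k}\Big(\frac{T_j}{T_k}\Big)^c\leq C_jT_j^{c-1}S_k^{-1}.
\]
As $c<1$, this is less than $2^{-j}r_k^{-6}\varkappa_k$ for all $k<j$ if $T_j$ is large.

\emph{The inactive levels $j>k$.} Here $t\in[t_k,t_j)$. By (B) and \eqref{Psi}, the contribution is at most $C\tau_k^c(\vartheta_j+\gamma_j/\gamma_k)$. On this time interval $\tau_k$ and $1/\varkappa_k$ are bounded independently of $\vartheta_j$ and $T_j$. So the contribution is less than $2^{-j}r_k^{-6}\varkappa_k$ for all $k<j$, if $\vartheta_j$ is small and $T_j$ is large.

Summing over $j$ completes the proof.
\end{proof}

\subsection{Step 3 - choice of the unstable parameters}

We first show that \eqref{boot} can fail only through the components $\xi^+_k$.

\begin{lemma}\label{lem_boot}
Let $r_0$ be large enough. Suppose that $|\xi_k^+(t)|\leq2$ whenever $k\le N$ and $t_k\leq t\leq t^*$. Then \eqref{boot} holds on $[0,t^*]$. Moreover, on this interval every active level satisfies $I_{k\alpha}\leq Cr_k^{-6}\tau_k^{1/4}$ and
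\begin{equation}\label{ode}
\Big|\frac{d\xi_k}{dt}-S_k^{-1}(\cL+c)\xi_k\Big|\leq\frac{b_0}2\,\varkappa_k.
\end{equation}
\end{lemma}

\begin{proof}
By (C) and the assumption, each level satisfies \eqref{boot} with strict inequalities at the moment when it becomes active. It therefore suffices to assume \eqref{boot} on an interval $[0,t']\subset[0,t^*]$ and to improve it there.

We apply Proposition~\ref{prop_conf} to an active level $k$, with $\epsilon=\epsilon_k$. The conditions at $\tau_k=1$ follow from (C) and $\phi\leq1$. The conditions on the circulations and the centres follow from \eqref{dev} and the bound on $\delta_k$. By Lemma~\ref{lem_inter} we can take $\ell\,d\tau_k=r_k^{-6}\varkappa_k\,dt$, which is admissible because $dt/S_k=d\tau_k/\tau_k$ and $\int_1^\infty t^{-9/8}dt=8$. Hence
\[
I_{k\alpha}\leq Cr_k^{-6}\tau_k^{1/4},\qquad R_{k\alpha}\leq Cr_k^{-1/2}\tau_k^{1/2},
\]
which improves the last two bounds in \eqref{boot}.

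The centre $x_{k\alpha}$ moves with the $f_{k\alpha}$-average of $u$, and the vortex $f_{k\alpha}$ itself does not contribute to this average. We expand the velocity of the other nine vortices, and also $\Theta_k$, around the centres of mass. Using Lemma~\ref{lem_inter}, \eqref{dev} and the bound on $I_{k\alpha}$, we obtain
\[
\frac{d\delta_{k\alpha}}{dt}=\frac1{S_k}\Big(V_\alpha(g_k,\zeta_k+\delta_k)-\mu(\zeta_{k\alpha}+\delta_{k\alpha})+\Theta_k(\zeta_{k\alpha})\Big)+O\big(r_k^{-6}\tau_k^{-c}\varkappa_k\big).
\]
By \eqref{nested} and \eqref{dev}, the expression in large brackets equals
\[
(\cL\delta_k)_\alpha+O\big((|\delta_k|+r_k^{-6})|\delta_k|\big)=(\cL\delta_k)_\alpha+O(r_k^{-8}\tau_k^{-c}).
\]
By Lemma~\ref{lem_mode}, the term $\tau_k^{-1/2-\nu}\psi_k$ in \eqref{xi} solves the linear equation exactly. Thus the left-hand side of \eqref{ode} is $O(r_k^{-1}\varkappa_k)$, and \eqref{ode} holds if $r_0$ is large.

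Finally, \eqref{split} and \eqref{ode} give $\frac d{dt}|\xi_k^-|\leq\frac1{16}t^{-9/8}$ whenever $|\xi_k^-|\geq1$. Since $|\xi_k^-(t_k)|<1$ by (C), we get $|\xi_k^-|\leq3/2$. Hence $|\xi_k|\leq5/2$, which improves the first bound in \eqref{boot}.
\end{proof}

\begin{lemma}\label{lem_shoot}
For every $N$ there is $p^N\in\mathcal P^N$ such that $|\xi_k^+(t)|\leq2$ for all $k\leq N$ and $t\geq t_k$.
\end{lemma}

\begin{proof}
For $0<t<t_k$ we define $\xi_k(t)=(t/t_k)\,\xi_k(t_k)$. Then every $\xi_k$ is a continuous function of $(t,p)\in(0,\infty)\times\mathcal P^N$. Let $\chi(t)=1+t^{-1/8}$, and let $t^*(p)\in(0,\infty]$ be the first time at which $|\xi_k^+|=\chi$ for some $k$. Since $\chi\leq2$ for $t\geq1$, it suffices to find $p$ with $t^*(p)=\infty$. Suppose that there is none.

Let $|\xi^+_k(t^*)|=\chi(t^*)$. We claim that $|\xi_k^+|-\chi$ has a positive right derivative at $t^*$. This is clear if $t^*<t_k$. If $t^*\geq t_k$, then Lemma~\ref{lem_boot} applies on $[0,t^*]$, and by \eqref{split} and \eqref{ode} the derivative is at least
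\[
\frac{b_0}{S_k}-\frac{b_0}2\,\varkappa_k+\frac18(t^*)^{-9/8}>0.
\]
It follows that $t^*$ is a continuous function of $p$.

The map $\Pi(p)=\big(\xi_k^+(t^*(p))\big)_{k\leq N}$ from $\mathcal P^N$ to $(E^+)^N$ is therefore continuous, and it never vanishes. Let $p\in\p\mathcal P^N$, so that $|p_k|=4$ for some $k$. By (C) we have $|\xi_k^+(t_k)|>3$, and so $t^*<t_k$. Hence $\Pi_k(p)$ is a positive multiple of $\xi^+_k(t_k)$, and (C) gives $\langle\Pi_k(p),p_k\rangle>0$. The linear homotopy from $\Pi$ to the identity thus has no zero on $\p\mathcal P^N$. By Brouwer's degree, $\Pi$ has a zero, which is a contradiction.
\end{proof}

\subsection{Step 4 - the velocity near the origin}

We take $p=p^N$, so that Lemma~\ref{lem_boot} applies for all time, and we prove \eqref{step1} and \eqref{step2} for $\omega^N$ and $k<N$. Let $t\in[t_k,t_{k+1}]$ and $z\in D_{2R}$.

For the levels $j<k$, \eqref{Wexp}, \eqref{field} and \eqref{Ebound} give
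\[
\sum_{j<k}\sup_{D_{r_k}}|u_j|\leq C_kt^{-1/2-c}.
\]
The integral of the right-hand side over $[t_k,\infty)$ is at most $r_k^{-4}$ if $t_k$ is large. For the levels $j>k$ we use (B). If $\vartheta_jt_j\leq2^{-j}\min_{l<j}r_l^{-4}$, they contribute at most $r_k^{-4}$ to the left-hand sides of \eqref{step1} and \eqref{step2}.

For the level $k$ put $y=z/\Lambda_k$, so that $|y|\leq2Rr_k^{-1}\tau_k^{-1/2}\leq1/5$. The expansion that led to \eqref{field}, with the improved bound on $I_{k\alpha}$, gives
\[
\mathcal E_k(y)=\cM\delta_k+O\big((|y|+|\delta_k|+r_k^{-6})|\delta_k|+r_k^{-6}\tau_k^{-c}\big).
\]
Using \eqref{Wexp}, \eqref{dev}, \eqref{xi} and Lemma~\ref{lem_mode}, we arrive at
\begin{equation}\label{uk}
u_k(z)=\frac{\Lambda_k}{S_k}\Big(w^\circ\frac{\bar z^4}{\bar\Lambda_k^4}+(\nu-i\Omega)\,\tau_k^{-1/2-\nu}r_k^{-4}\bar e_kv_k+O_R\big(r_k^{-5}\tau_k^{-c}\big)\Big).
\end{equation}
In particular $|u_k|\leq C_Rr_k^{-3}\tau_k^{1/2-c}S_k^{-1}$ on $D_{2R}$, and the time integral of this bound is $C_Rr_k^{-3}$, since $c>1/2$. The fields $u_j$ with $j\leq k$ are antiholomorphic near $D_{2R}$, so Cauchy's estimates give \eqref{step1}.

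Next we integrate \eqref{uk} over $[t_k,\infty)$, recalling that $\Lambda_k=r_ke_k\tau_k^\mu$. The first term gives
\[
r_k^{-3}e_k^5w^\circ\bar z^4\int_1^\infty\tau^{\mu-4\bar\mu-1}\,d\tau=r_k^{-3}w_*e_k^5\bar z^4.
\]
The second term gives $r_k^{-3}v_k$, and the third gives $O_R(r_k^{-4})$. The part of the integral with $t\geq t_{k+1}$ is $O_R(r_k^{-4})$, provided that $t_{k+1}$ is so large that $\tau_k(t_{k+1})^{c-1/2}\geq r_k$. This proves \eqref{step2}.

It remains to let $N\to\infty$. Along a diagonal subsequence, $p^N_k$ converges for every $k$. By (A) and the continuity of each $\omega^l_0$ in $p$, the data $\omega_0^N(p^N)$ converge in $\cS$ along this subsequence to some $\omega_0$. By \eqref{cont}, the corresponding solution satisfies \eqref{step1} and \eqref{step2} for every $k$. Taking $\omega(t_1)\in\cS$ as the new initial datum completes the proof of Proposition~\ref{prop_glue}. \qed

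\section{Universality and shadowing}\label{sec_proofs}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Fix $n$, and assume without loss of generality that $m_n\geq1$. Lemma~\ref{lem_control}, applied to $\p_sF_s\circ F_s^{-1}$, gives smooth $v,w\colon[n,n+1]\to\CC$ such that the flow of $U=v+w\bar z^4$ is $\varepsilon_n/2$-close to $F_s\circ F_n^{-1}$ in $C^{m_n}(D_{R_n})$. Choose $R'$ so that this flow maps $D_{R_n}$ into $D_{R'-1}$, and let
\[
A=1+\max|v|+\max|w/w_*|.
\]

For a large integer $M$, divide $[n,n+1]$ into $2M$ equal intervals. To each of them we attach a triple $(r_k,v_k,e_k)$ with $r_k^{-3}=A/(2M)$. On the two intervals that make up $[n+\frac{l-1}M,n+\frac lM]$ we take $v_k=v(n+\frac lM)/A$, and we choose the two numbers $e_k$ so that the average of $w_*e_k^5$ is $w(n+\frac lM)/A$. This is possible because every point of the unit disc is the average of two points of the unit circle.

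Suppose that $u$ satisfies \eqref{step1} and \eqref{step2} for these triples, and let $\theta$ map the interval attached to $(r_k,v_k,e_k)$ affinely onto $[t_k,t_{k+1}]$. The flow of $\tilde U(s)=\theta'(s)u(\theta(s))$, started at $s=n$, is $\Phi_{\theta(s)}\circ\Phi^{-1}_{\theta(n)}$. For large $M$ we have
\[
\int_n^{n+1}\|\tilde U\|_{C^{m_n+1}(D_{R'})}\,ds\leq C',\qquad
\sup_s\Big\|\int_n^s(\tilde U-U)\,ds'\Big\|_{C^0(D_{R'})}\leq C'M^{-1/3},
\]
where $C'$ depends only on $m_n$, $R'$, $v$ and $w$. By Lemma~\ref{lem_flow} we can fix $M$, independently of $u$ and of the times $t_k$, so that $r_k\geq r_0$ and the two flows are $\varepsilon_n/2$-close in $C^{m_n}(D_{R_n})$.

We now list the triples obtained for $n=0,1,2,\dots$ in one sequence and apply Proposition~\ref{prop_glue}. Since $t_1=0$ and $t_k\to\infty$, the resulting map $\theta$ is a homeomorphism of $[0,\infty)$.
\end{proof}

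\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $0<d_n\leq2^{-n-1}$. By Theorem~\ref{thm1}, applied with $D_{R_n}\supset F_n(D_{R+2})$, $m_n=n+3$ and sufficiently small errors, there is a solution for which the maps
\[
E_{n,s}=F_s^{-1}\circ\Phi_{\theta(s)}\circ\Phi_{\theta(n)}^{-1}\circ F_n,\qquad s\in[n,n+1],
\]
satisfy $\|E_{n,s}^{\pm1}-\id\|_{C^{n+2}(D_{R+1})}\leq d_n$. Put $E_n=E_{n,n+1}$ and
\[
h_{n,l}=E_n^{-1}\circ\dots\circ E_{l-1}^{-1}\qquad\text{for }l\geq n,
\]
with $h_{n,n}=\id$. Since $E_l^{-1}$ maps $D_{R+2^{-l-1}}$ into $D_{R+2^{-l}}$, the chain rule gives
\begin{align*}
\|h_{n,l+1}\|_{C^{n+2}(D_{R+2^{-l-1}})}&\leq(1+C_nd_l)\,\|h_{n,l}\|_{C^{n+2}(D_{R+2^{-l}})},\\
\|h_{n,l+1}-h_{n,l}\|_{C^{n+1}(D_R)}&\leq C_nd_l\,\|h_{n,l}\|_{C^{n+2}(D_{R+2^{-l}})},
\end{align*}
where $C_n$ depends only on $n$. Hence $h_{n,l}$ converges as $l\to\infty$ to a map $h_n$ with
\[
\|h_n-\id\|_{C^{n+1}(D_R)}\leq C_{n,R}\sum_{l\geq n}d_l.
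\]

Let $h=h_0$. The product $h_{0,n}$ telescopes to $\Phi^{-1}_{\theta(n)}\circ F_n$, so $h=\Phi_{\theta(n)}^{-1}\circ F_n\circ h_n$ for every $n$. Thus $h$ is smooth and area-preserving, and
\[
\Phi_{\theta(s)}\circ h=F_s\circ E_{n,s}\circ h_n\qquad\text{for }s\in[n,n+1].
\]
If the $d_n$ are small enough, in terms of $R$, $(F_s)$ and $(\varepsilon_n)$, the right-hand side is $\varepsilon_n$-close to $F_s$ in $C^n(D_R)$. Moreover, $h$ is then $C^1$-close to the identity, so it is an embedding.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In each case we apply Theorem~\ref{thm2} with $R=1$ and $\varepsilon_n\to0$.

(i) Any area-preserving diffeomorphism $G$ of $\R^2$ is joined to an element of the connected group $SL_2(\R)$ by the smooth path $\lambda G(0)+\lambda^{-1}(G(\lambda\,\cdot)-G(0))$, $\lambda\in[0,1]$. The group of these diffeomorphisms is also separable in $C^\infty_{\mathrm{loc}}$. So there is an incompressible motion for which the sequence $(F_n)$ passes infinitely often through each element of a countable dense set. This gives (i).

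(ii) The group of area-preserving diffeomorphisms of $D_1$ is connected \cite{Sm,Mo}. Hence $F$ is the time-one map of a smooth divergence-free field that is tangent to $\p D_1$ and $1$-periodic in time. Extending its stream function to a compactly supported one, we obtain an incompressible motion that preserves $D_1$ and satisfies $F_{n+\sigma}=F_\sigma\circ F^n$ there. We take $t_n=\theta(n)$.

(iii) Katok \cite{Ka} constructed a smooth area-preserving diffeomorphism $F$ of $D_1$ that is Bernoulli, and hence mixing. We use the motion from (ii). For $\varphi\in C(\R^2)$, $\sigma\in[0,1]$ and $t=\theta(n+\sigma)$,
\[
\int(\rho_0\circ\Phi_t^{-1})\,\varphi=\int_{D_1}(\rho_0\circ h)\,(\varphi\circ F_\sigma\circ F^n)+o(1)
\]
as $n\to\infty$. The functions $\varphi\circ F_\sigma$ form a compact subset of $C(D_1)$, and each has integral $\int_{D_1}\varphi$. By mixing, the right-hand side tends to $\pi^{-1}\int\rho_0\int_{D_1}\varphi$, uniformly in $\sigma$.
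\end{proof}

\end{document}
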